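# The Griffiths Conjecture for Associated Curves and Schubert Varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ahlfors proved in 1941 that the defects of the $p$-th associated curve of a linearly nondegenerate entire curve in $\mathbb P^{n-1}$, relative to Schubert divisors in general position, have sum at most $\binom np$. For general Schubert divisors, a conjecture of Griffiths predicts the bound $n$. We prove the predicted inequality for all log canonical arrangements of Schubert varieties in Grassmannians and flag varieties. For divisors, it holds with truncated counting functions. We also show that the coefficient $n$ in this inequality cannot be lowered, even for general arrangements.

Let $V=\mathbb C^n$ with $n\ge2$. Let $f\colon\mathbb C\to\mathbb P(V)=\mathbb P^{n-1}$ be a holomorphic map whose image lies in no hyperplane, and let $F\colon\mathbb C\to V\setminus\{0\}$ be a holomorphic lift of $f$. Our notation from Nevanlinna theory is collected in Section 1.

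**Definition 0.1.** For $1\le p\le n$ let $F_p=F\wedge F'\wedge\dots\wedge F^{(p-1)}$. If $p<n$, then $F_p$ defines a holomorphic map $f_p$ from $\mathbb C$ to the Grassmannian $\mathrm{Gr}_p$ of $p$-dimensional subspaces of $V$. This is the **$p$-th associated curve** of $f$, and $T_p$ denotes its characteristic function in the Plücker embedding. A **Schubert divisor** is the zero divisor $D_\alpha\subset\mathrm{Gr}_p$ of a nonzero decomposable form $\alpha=\ell_1\wedge\dots\wedge\ell_p$, with $\ell_a\in V^*$.

Thus $f_p(z)\in D_\alpha$ when the osculating $(p-1)$-plane of $f$ at $z$ meets the linear space $\ell_1=\dots=\ell_p=0$. The classical theorem on these incidences is due to Ahlfors [1941], with the truncation added by Fujimoto [1982].

**Theorem 0.2.** *Let $D_1,\dots,D_q$ be Schubert divisors, given by forms of which any $\binom np$ or fewer are linearly independent. Then*
$$\Big(q-\binom np\Big)T_p(r)\le\sum_{j=1}^qN^{[p(n-p)]}(r,D_j)+S(r).$$

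For other treatments and extensions, see Cowen and Griffiths [1976] and Huynh and Xie [2020pre].

**Remark 0.3.** Under this hypothesis the constant $\binom np$ is attained (Example 6.1). For general Schubert divisors, however, one can also apply theorems valid on any projective variety. Put $d=p(n-p)=\dim\mathrm{Gr}_p$. The sum of the defects is at most $2d$ by Eremenko and Sodin [1992], and at most $d+1$ by Ru [2009] if $f_p$ has Zariski-dense image.

The following conjecture predicts a still smaller constant (see Griffiths [1972] and Vojta [2011]).

**Conjecture 0.4.** *Let $D$ be a normal crossings divisor on a smooth projective variety $X$, let $H$ be ample, and let $\epsilon>0$. Then every holomorphic map $g\colon\mathbb C\to X$ with Zariski-dense image satisfies*
$$m_g(r,D)\le T_{g,-K_X}(r)+\epsilon T_{g,H}(r)$$
*for all $r$ outside a set of finite measure.*

By passing to a log resolution, the conjecture implies the same inequality with $D$ replaced by any log canonical combination $\sum c_jY_j$ of closed subschemes. On $\mathrm{Gr}_p$ we have $-K=\mathcal O(n)$, so the predicted constant is $n$. This is less than $d+1$ whenever $1<p<n-1$.

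We prove this prediction for associated curves and the following class of targets.

**Definition 0.5.** Let $X$ be the variety of flags in $V$ of dimensions $p_1<\dots<p_s$, where $0<p_1$ and $p_s<n$. Write $\hat f=(f_{p_1},\dots,f_{p_s})\colon\mathbb C\to X$. A proper closed subscheme of $X$ is of **Schubert type** if it is cut out by finitely many sections, each of which is a product of nonzero decomposable forms with degrees among $p_1,\dots,p_s$.

Every Schubert variety, relative to any reference flag, is of Schubert type, because it is cut out by Plücker coordinates [Ramanathan 1987]. The class is closed under sums and products of ideals.

**Theorem 0.6.** *Let $Y_1,\dots,Y_q\subset X$ be of Schubert type, and let $c_1,\dots,c_q\ge0$ be real numbers such that $(X,\sum c_jY_j)$ is log canonical.*

*(a) We have*
$$\sum_{j=1}^qc_j\,m(r,Y_j)+N_{\rm ram}(r)\le T_{-K_X}(r)+S(r).\tag{0.6.1}$$
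*Here all functions refer to $\hat f$, and $N_{\rm ram}\ge0$ is the ramification term (1.3).*

*(b) If each $Y_j$ is the pull-back of a Schubert divisor on $\mathrm{Gr}_{p(j)}$, then*
$$\sum_{j=1}^qc_jT_{p(j)}(r)-T_{-K_X}(r)\le\sum_{j=1}^qc_jN^{[p(j)(n-p(j))]}(r,Y_j)+S(r).\tag{0.6.2}$$

The map $\hat f$ need not have Zariski-dense image.

**Corollary 0.7.** *For each $q$ there is a dense Zariski-open set of $q$-tuples of Schubert divisors in $\mathrm{Gr}_p$ such that every linearly nondegenerate $f$ satisfies*
$$(q-n)\,T_p(r)\le\sum_{j=1}^qN^{[p(n-p)]}(r,D_j)+S(r).$$
*In particular, if $f$ is transcendental, then $\sum_j\delta(D_j)\le n$.*

Our second theorem shows that the coefficient $n$ is correct for all $n$ and $p$.

**Theorem 0.8.** *Let $q\ge np(n-p)$, and let $D_1,\dots,D_q$ be general Schubert divisors in $\mathrm{Gr}_p$. Then there is a transcendental, linearly nondegenerate $f$ such that, for every $c<n$, the inequality*
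$$\sum_{j=1}^qm(r,D_j)>c\,T_p(r)$$
*holds on a set of $r$ of infinite measure.*

When $p=1$, Corollary 0.7 is the theorem of Cartan [1933] for general hyperplanes, and the case $p=n-1$ is dual to it. The first new case concerns tangent lines of a curve in $\mathbb P^3$, where the constants $6$ of Ahlfors and $5$ of Ru become $4$. We do not treat arbitrary curves or arbitrary divisors. In that generality Conjecture 0.4 is open in higher dimensions; for recent work on surfaces, see Guo, Hou, and Xie [2026pre] and the preprint arXiv:2612.40979.

Theorem 0.6 is obtained from two independent statements. The first (Proposition 2.4) is a version of (0.6.1) for a single invertible matrix. The singular values of the matrix determine a polydisc in $X$, and log canonicity bounds the volume of that polydisc. The second (Proposition 3.2) says that, as far as decomposable forms are concerned, $\hat f$ may be replaced by the matrix of derivatives of a lift of $f$. The use of singular values is parallel to the analogy between associated curves and successive minima in Vojta [1987, Ch. 6].

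Section 1 fixes notation. Sections 2 and 3 prove the two statements just described, and Section 4 combines them. Section 5 deals with general arrangements. Section 6 gives examples with maximal defect sum, and Section 7 proves Theorem 0.8.

## §1. Notation and Conventions

We give $V$ its standard Hermitian norm and standard basis $v_1,\dots,v_n$. Exterior powers and duals carry the induced norms, and linear maps carry operator norms. The mean of a function $u$ on the circle $|z|=r$ is written $\langle u\rangle_r$. We always take $r\ge1$.

Let $N_p(r)$ be the counting function of the common zeros of the coordinates of $F_p$. Then
$$T_p(r)=\langle\log\|F_p\|\rangle_r-N_p(r).$$
By Jensen's formula, $T_n$ is constant. Put $T=T_1$. The symbol $S(r)$ denotes a quantity that is $O(\log^+T(r)+\log r)$ as $r\to\infty$ outside a set of finite Lebesgue measure.

Given $z_0\in\mathbb C$, there is a basis $x_1,\dots,x_n$ of $V^*$ such that
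$$\operatorname{ord}_{z_0}x_a(F)=\rho_a+a-1,\qquad 0=\rho_1\le\dots\le\rho_n.\tag{1.1}$$
The Wronskian of $p$ functions with distinct vanishing orders $o_1,\dots,o_p$ has order $\sum o_a-\binom p2$. Hence $F_p$ has order $\rho_1+\dots+\rho_p$ at $z_0$.

For $X$ as in Definition 0.5, set $p_0=0$, $p_{s+1}=n$, and $\kappa_i=p_{i+1}-p_{i-1}$. Then $-K_X$ is the sum of the Plücker classes with coefficients $\kappa_i$, so
$$T_{-K_X}=\sum_{i=1}^s\kappa_iT_{p_i}.$$
Let $R$ be the set of pairs $(a,b)$ in $\{1,\dots,n\}$ with $a\le p_i<b$ for some $i$, and let $d=\#R=\dim X$. For all real $y_1,\dots,y_n$,
$$\sum_{(a,b)\in R}(y_a-y_b)=\sum_{i=1}^s\kappa_i(y_1+\dots+y_{p_i})-p_s(y_1+\dots+y_n).\tag{1.2}$$
Indeed, if $p_{i-1}<a\le p_i$, then $y_a$ has coefficient $n-p_i-p_{i-1}$ on both sides. In particular, $\sum\kappa_ip_i=p_sn$. Define
$$N_{\rm ram}=p_sN_n-\sum_{i=1}^s\kappa_iN_{p_i}.\tag{1.3}$$
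By (1.2), this counts $z_0$ with multiplicity $\sum_{(a,b)\in R}(\rho_b-\rho_a)\ge0$.

Let $\alpha$ be a nonzero decomposable form of degree $p\in\{p_1,\dots,p_s\}$. If $\xi\in\bigwedge^pV$ represents the $p$-dimensional member of a flag $x$, put
$$\lambda_\alpha(x)=\log\frac{\|\alpha\|\,\|\xi\|}{|\alpha(\xi)|}\ge0.$$
For each subscheme $Y$ of Schubert type we fix defining sections $\prod_l\alpha_{kl}$, indexed by $k$. Then
$$\lambda_Y=\min_k\sum_l\lambda_{\alpha_{kl}}\tag{1.4}$$
is a Weil function for $Y$. Each $\alpha(F_p)$ is a Wronskian of linearly independent functions, so $\hat f(\mathbb C)\not\subset Y$. We set $m(r,Y)=\langle\lambda_Y\circ\hat f\rangle_r$. When $X=\mathrm{Gr}_p$, the defect is $\delta(Y)=\liminf m(r,Y)/T_p(r)$.

For a Schubert divisor $D$, we write $N(r,D)$ for the counting function, and $N^{[k]}(r,D)$ for its truncation at level $k$. Jensen's formula shows that $m(r,D)+N(r,D)-T_p(r)$ is constant. This is the First Main Theorem.

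Finally, let $\mu\colon X'\to X$ be a log resolution of $Y_1,\dots,Y_q$. Write $\mu^{-1}Y_j=\sum_Ea_{jE}E$ and $K_{X'/X}=\sum_Ek_EE$. The pair $(X,\sum c_jY_j)$ is **log canonical** if $\sum_jc_ja_{jE}\le k_E+1$ for all $E$. For its basic properties, including the description by integrability, see Kollár [1997].

## §2. An Inequality for Matrices

No holomorphic curve appears in this section. We fix $X$, $Y_j$, and $c_j$ as in Theorem 0.6, and write $\lambda=\sum c_j\lambda_{Y_j}$. Volumes on $X$ refer to the unitarily invariant probability measure.

**Definition 2.1.** Let $M\in\mathrm{GL}(V)$. For a nonzero decomposable form $\alpha$ of degree $p$, put
$$\lambda_\alpha(M)=\log\frac{\|\alpha\|\,\|\bigwedge^pM\|}{\|\alpha\circ\bigwedge^pM\|}\ge0.$$
Define $\lambda_Y(M)$ by (1.4), and let $\lambda(M)=\sum c_j\lambda_{Y_j}(M)$. Also let
$$A(M)=\sum_{i=1}^s\kappa_i\log\big\|\textstyle\bigwedge^{p_i}M\big\|-p_s\log|\det M|.$$

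If $\sigma_1\ge\dots\ge\sigma_n>0$ are the singular values of $M$, then $\|\bigwedge^pM\|=\sigma_1\cdots\sigma_p$. So (1.2) gives
$$A(M)=\sum_{(a,b)\in R}\log\frac{\sigma_a}{\sigma_b}\ge0.\tag{2.1.1}$$

**Lemma 2.2.** *There is a constant $C$ such that $\int_Xe^{2(1-\eta)\lambda}\le C\eta^{-d}$ for all $\eta\in(0,1)$.*

*Proof.* Pull the integral back to the log resolution $X'$. Cover $X'$ by finitely many coordinate polydiscs in which the relevant divisors are coordinate hyperplanes. On each of them the integrand, including the Jacobian, is at most a constant independent of $\eta$ times
$$\prod_{i=1}^d|w_i|^{2(k_i-(1-\eta)a_i)},$$
where $k_i\ge0$ and $0\le a_i\le k_i+1$. Since $k_i+1-(1-\eta)a_i\ge\eta$, the integral in each variable is $O(1/\eta)$. ∎

**Lemma 2.3.** *There is a constant $C$ with the following property. For each $M\in\mathrm{GL}(V)$ there is a compact set $P\subset X$ such that*

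*(a) $\operatorname{vol}(P)\ge C^{-1}e^{-2A(M)}$; and*

*(b) $\lambda_\alpha(x)\ge\lambda_\alpha(M)-C$ for all $x\in P$ and all nonzero decomposable forms $\alpha$ with degree in $\{p_1,\dots,p_s\}$.*

*Proof.* Write $M=U\sigma U'$, with $U$ and $U'$ unitary and $\sigma=\operatorname{diag}(\sigma_1,\dots,\sigma_n)$. Let $x_0\in X$ be the standard flag. Consider the matrices $u$ that have ones on the diagonal, arbitrary entries $u_{ba}$ for $(a,b)\in R$, and zeros elsewhere. The map $u\mapsto ux_0$ is an open embedding $\mathbb C^R\to X$. Put
$$P=\{U\sigma u\,x_0:\ |u_{ba}|\le1\text{ for all }(a,b)\in R\}.$$

We have $\sigma ux_0=\sigma u\sigma^{-1}x_0$. Hence $U^{-1}P$ is the polydisc in $\mathbb C^R$ with radii $\sigma_b/\sigma_a\le1$. The density of the invariant measure is bounded below on the unit polydisc, so (a) follows from (2.1.1).

Now let $x=U\sigma ux_0\in P$. Its $p$-dimensional member is represented by
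$$\xi=\textstyle\bigwedge^p(U\sigma u)(v_1\wedge\dots\wedge v_p).$$
The upper left $p\times p$ minor of $\sigma u$ is $\sigma_1\cdots\sigma_p$, so $\|\xi\|\ge\|\bigwedge^pM\|$. On the other hand, $U\sigma u=M(U')^{-1}u$, and $\|u\|\le n$. Therefore $|\alpha(\xi)|\le n^p\|\alpha\circ\bigwedge^pM\|$. This gives (b). ∎

**Proposition 2.4.** *There is a constant $C$ such that, for all $M\in\mathrm{GL}(V)$,*
$$\lambda(M)\le A(M)+\frac d2\log\big(2+A(M)\big)+C.\tag{2.4.1}$$

*Proof.* By Lemma 2.3b and (1.4), we have $\lambda\ge\lambda(M)-O(1)$ on $P$. Restrict the integral of Lemma 2.2 to $P$, and use Lemma 2.3a. This gives
$$(1-\eta)\lambda(M)\le A(M)+\frac d2\log\frac1\eta+O(1),$$
uniformly in $M$ and $\eta$. Taking $\eta=1/2$ shows that $\lambda(M)\le2A(M)+O(1)$. Now take $\eta=1/(2+A(M))$. Then $\eta\lambda(M)$ is bounded, and (2.4.1) follows. ∎

## §3. The Matrix of Derivatives

The analytic input is a known consequence of the lemma on the logarithmic derivative; compare Frank and Hennekemper [1981]. We include the proof.

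**Lemma 3.1.** *Let $g_1,\dots,g_p$ be linearly independent meromorphic functions on $\mathbb C$, with Wronskian $W$. For $J=(j_1,\dots,j_p)\in\mathbb Z_{\ge0}^p$, let $W_J=\det\big(g_a^{(j_b)}\big)$. Then*
$$\big\langle\log^+|W_J/W|\big\rangle_r=O\Big(\log^+\sum_aT(r,g_a)+\log r\Big)$$
*as $r\to\infty$ outside a set of finite measure. If the $g_a$ have finite order, no exceptional set is needed.*

*Proof.* Let $h_a=W(g_1,\dots,g_a)/W(g_1,\dots,g_{a-1})$, where the empty Wronskian is $1$. By induction on $a$,
$$\Big(\frac d{dz}-\frac{h_a'}{h_a}\Big)\cdots\Big(\frac d{dz}-\frac{h_1'}{h_1}\Big)g=\frac{W(g_1,\dots,g_a,g)}{W(g_1,\dots,g_a)},$$
because both sides are monic operators of order $a$ that annihilate $g_1,\dots,g_a$.

Let $\mathcal R$ be the $\mathbb C$-algebra generated by all the functions $h_a^{(k)}/h_a$. It is closed under differentiation, and it contains the coefficients of the above operator for $a=p$. Repeatedly differentiating the resulting differential equation gives
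$$g_a^{(j)}=\sum_{i=0}^{p-1}b_{ji}\,g_a^{(i)},$$
with $b_{ji}\in\mathcal R$ independent of $a$. Hence $W_J/W$ is a minor of $(b_{ji})$, and so it lies in $\mathcal R$.

Outside a set of finite measure, $T(r,h_a)=O(\sum_bT(r,g_b)+\log r)$. If the $g_b$ have finite order, then so does $h_a$. The result now follows from the lemma on the logarithmic derivative [Hayman 1964]. ∎

Let $\phi$ be the first coordinate of $F$, and let $G=F/\phi$. Then $T(r,\ell(G))\le T(r)+O(1)$ for each $\ell\in V^*$, and
$$G_p:=G\wedge G'\wedge\dots\wedge G^{(p-1)}=\phi^{-p}F_p.$$
Let $M(z)$ be the matrix with columns $G(z),G'(z),\dots,G^{(n-1)}(z)$. It is defined and invertible outside a discrete set.

**Proposition 3.2.**

*(a) For $1\le p\le n$, the function $\omega_p=\log\big(\|\bigwedge^pM\|/\|G_p\|\big)$ is nonnegative, and $\langle\omega_p\rangle_r=S(r)$.*

*(b) If $Y$ is of Schubert type, then $m(r,Y)=\langle\lambda_Y(M)\rangle_r+S(r)$.*

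*(c) We have $\langle A(M)\rangle_r=T_{-K_X}(r)-N_{\rm ram}(r)+S(r)$.*

*Proof.* Let $\alpha=\ell_1\wedge\dots\wedge\ell_p\ne0$, and put $g_a=\ell_a(G)$. The coordinates of $\alpha\circ\bigwedge^pM$ are the determinants $W_J$ with $0\le j_1<\dots<j_p<n$. One of them is $W=\alpha(G_p)$. By Lemma 3.1, the function
$$\omega_\alpha=\log\frac{\|\alpha\circ\bigwedge^pM\|}{|\alpha(G_p)|}$$
is therefore nonnegative and has mean $S(r)$.

Since $G_p=(\bigwedge^pM)(v_1\wedge\dots\wedge v_p)$, we have $\omega_p\ge0$. Also $\omega_p\le\sum_\alpha\omega_\alpha+O(1)$, where $\alpha$ runs over the Plücker coordinates. This proves (a).

By definition, $\lambda_\alpha\circ\hat f-\lambda_\alpha(M)=\omega_\alpha-\omega_p$. The absolute value of this difference has mean $S(r)$, so (b) follows from (1.4).

For (c), the identity $\sum\kappa_ip_i=p_sn$ shows that the powers of $\phi$ cancel in $A(M)$. Thus
$$A(M)=\sum_i\kappa_i\big(\log\|F_{p_i}\|+\omega_{p_i}\big)-p_s\log|F_n|.$$
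Take means, and use (a) and (1.3). ∎

**Remark 3.3.** This is the step at which decomposability is essential. For example, if $\alpha$ is a symplectic form on $\mathbb C^4$, then $\alpha(F_2)$ vanishes identically on every contact curve.

We also recover the classical comparison of the characteristic functions [Weyl and Weyl 1938].

**Corollary 3.4.** *For $1\le p<n$,*
$$\frac{n-p}{n-1}\,T(r)-S(r)\le T_p(r)\le p\,T(r)+S(r).$$

*Proof.* Put $T_0=N_0=0$. As a function of $p$, the quantity $\log\|\bigwedge^pM\|$ is concave, whereas $N_p(r)$ is convex by (1.1). Proposition 3.2a therefore gives $T_{p-1}+T_{p+1}\le2T_p+S(r)$ for $0<p<n$. Since $T_0=0$ and $T_n$ is constant, both inequalities follow. ∎

## §4. Proof of the Main Theorem

*Proof of Theorem 0.6a.* Apply Proposition 2.4 to $M(z)$, and take means. By Proposition 3.2b and concavity of the logarithm,
$$\sum_jc_j\,m(r,Y_j)\le\langle A(M)\rangle_r+\frac d2\log\big(2+\langle A(M)\rangle_r\big)+S(r).$$
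Proposition 3.2c and Corollary 3.4 give $\langle A(M)\rangle_r\le O(T(r))+S(r)$, so the logarithmic term is $S(r)$. Substituting Proposition 3.2c for the first term gives (0.6.1). ∎

The truncation comes from a second application of Proposition 2.4.

*Proof of Theorem 0.6b.* Fix $z_0\in\mathbb C$, and let $x_a$ and $\rho_a$ be as in (1.1). Let $\mu_j$ be the intersection multiplicity of $\hat f$ with $Y_j$ at $z_0$. By part (a) and the First Main Theorem, it suffices to prove that
$$\sum_jc_j\max\big\{0,\ \mu_j-p(j)(n-p(j))\big\}\le\sum_{(a,b)\in R}(\rho_b-\rho_a).\tag{4.1}$$

Let $Y_j$ be defined by $\alpha=\ell_1\wedge\dots\wedge\ell_p$, where $p=p(j)$. After row reduction, we may assume that there are indices $i_1<\dots<i_p$ such that $\ell_a$ is $x_{i_a}$ plus a combination of the $x_i$ with $i>i_a$. Then $\ell_a(F)$ has order $\rho_{i_a}+i_a-1$. These orders are distinct, so
$$\mu_j=\nu_j+\sum_{a=1}^p(i_a-a)\le\nu_j+p(n-p),\qquad\text{where }\ \nu_j=\sum_{a=1}^p(\rho_{i_a}-\rho_a)\ge0.\tag{4.2}$$

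For $t>0$, define $M_t\in\mathrm{GL}(V)$ by $x_a\circ M_t=e^{-\rho_at}x_a$. As $t\to\infty$,
$$\log\|\textstyle\bigwedge^pM_t\|=-(\rho_1+\dots+\rho_p)t+O(1)$$
and
$$\log\|\alpha\circ\textstyle\bigwedge^pM_t\|\le-(\rho_{i_1}+\dots+\rho_{i_p})t+O(1).$$
Hence $\lambda_{Y_j}(M_t)\ge\nu_jt-O(1)$. Also, by (1.2),
$$A(M_t)=t\sum_{(a,b)\in R}(\rho_b-\rho_a)+O(1).$$
Divide (2.4.1) by $t$ and let $t\to\infty$. This gives $\sum_jc_j\nu_j\le\sum_{(a,b)\in R}(\rho_b-\rho_a)$, which together with (4.2) proves (4.1). ∎

## §5. General Arrangements

Two standard facts show that general arrangements satisfy the hypothesis of Theorem 0.6.

**Lemma 5.1.** *If $D$ is the pull-back to $X$ of a Schubert divisor on $\mathrm{Gr}_p$, then $(X,D)$ is log canonical.*

*Proof.* Log canonicity can be tested after a smooth surjective pull-back. So we may assume that $X=\mathrm{Gr}_p$, and then pull back to the space of $n\times p$ matrices of rank $p$. In suitable coordinates, $D$ is given there by the determinant of a $p\times p$ block.

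It therefore suffices to show that $|\det|^{-2c}$ is integrable for the Gaussian measure on $p\times p$ matrices whenever $0<c<1$. Now $|\det|$ is the product of the distances from each column to the span of the preceding ones. Conditionally on the preceding columns, each distance is the norm of a standard Gaussian vector in some $\mathbb C^k$ with $k\ge1$. Such a norm has a finite moment of order $-2c$. ∎

**Lemma 5.2.** *Suppose that $(X,c_jY_j)$ is log canonical for each $j$. Then $(X,\sum c_j\,g_jY_j)$ is log canonical for all $(g_1,\dots,g_q)$ in a dense Zariski-open subset of $\mathrm{GL}(V)^q$.*

*Proof.* A product of log resolutions shows that $(X^q,\sum c_j\,\mathrm{pr}_j^{-1}Y_j)$ is log canonical. Since $X$ is homogeneous, the morphism
$$X\times\mathrm{GL}(V)^q\to X^q,\qquad(x,g_1,\dots,g_q)\mapsto(g_1^{-1}x,\dots,g_q^{-1}x)$$
is smooth. So the pulled-back pair is also log canonical. By generic smoothness, a log resolution of this pair restricts to a log resolution of its general fiber over $\mathrm{GL}(V)^q$, with the same coefficients. That fiber is $(X,\sum c_j\,g_jY_j)$. ∎

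*Proof of Corollary 0.7.* All Schubert divisors in $\mathrm{Gr}_p$ are translates of one another. By Lemmas 5.1 and 5.2, the pair $(\mathrm{Gr}_p,\sum D_j)$ is log canonical for general $D_j$. Since $T_{-K}=nT_p$, the inequality is Theorem 0.6b.

If $f$ is transcendental, then Corollary 3.4 shows that $S(r)=o(T_p(r))$ outside a set of finite measure. The defect relation then follows from Theorem 0.6a. ∎

The same reasoning gives two further consequences.

**Corollary 5.3.**

*(a) Let $\Omega_1,\dots,\Omega_q\subsetneq\mathrm{Gr}_p$ be general translates of Schubert varieties, and let $c_j$ be the log canonical threshold of $\Omega_j$ (its codimension, if $\Omega_j$ is smooth). If $f$ is transcendental, then $\sum_jc_j\,\delta(\Omega_j)\le n$.*

*(b) For $p=1,\dots,n-1$, let $D_{p1},\dots,D_{pq_p}$ be Schubert divisors in $\mathrm{Gr}_p$. If the whole collection is general, then*
$$\sum_{p=1}^{n-1}\sum_{j=1}^{q_p}m(r,D_{pj})\le2\sum_{p=1}^{n-1}T_p(r)+S(r).$$

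*Proof.* Apply Lemma 5.2 and Theorem 0.6a. For (b), use Lemma 5.1 on the variety of complete flags, where $\kappa_i=2$ for all $i$. ∎

For a plane curve and its dual, (b) gives the bound $2(T_1+T_2)$. Applying Cartan's theorem to the two curves separately gives $3(T_1+T_2)$.

## §6. Examples: Exponential Curves

**Example 6.1.** Let $F=(e^{\gamma_1z},\dots,e^{\gamma_nz})$ with distinct $\gamma_a$. Every Plücker coordinate of $F_p$ is a nonzero constant times an exponential. Thus $f_p$ omits all $\binom np$ coordinate divisors, and the constant in Theorem 0.2 is attained. In particular, this arrangement is not log canonical when $1<p<n-1$.

Now keep only the $n$ divisors whose index sets are cyclic intervals $\{i+1,\dots,i+p\}$ modulo $n$. Their union is compatibly Frobenius split in every positive characteristic [Knutson, Lam, and Speyer 2013], and is therefore log canonical [Hara and Watanabe 2002]. So for every $p$ there is a log canonical arrangement with defect sum exactly $n$.

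**Example 6.2.** Let $n=2p$, and take two groups of $p^2$ general Schubert divisors. Since $\dim\mathrm{Gr}_p=p^2$, the divisors in each group have a common point. Call these points $\Lambda_+$ and $\Lambda_-$. By generality, $V=\Lambda_+\oplus\Lambda_-$. In a basis adapted to this decomposition, let
$$F=(e^z,ze^z,\dots,z^{p-1}e^z,\ e^{-z},ze^{-z},\dots,z^{p-1}e^{-z}).$$

A Plücker coordinate that uses $a$ of the first $p$ entries is a polynomial times $e^{(2a-p)z}$. For $a=0$ and $a=p$, the polynomial is a nonzero constant. Hence $T_p(r)=2pr/\pi+O(\log r)$.

If $\Lambda_\pm\in D_\alpha$, then $\alpha(F_p)$ has no term in $e^{\pm pz}$. So $m(r,D_\alpha)\ge2r/\pi-O(\log r)$. Each of the $2p^2$ divisors thus has defect at least $1/p$, and equality holds in the defect relation of Corollary 0.7.

For general arrangements with $1<p<n-1$ and $n\ne2p$, we do not know whether the defect sum can equal $n$. Theorem 0.8 concerns the coefficient in the second main theorem, rather than the limits inferior that define defects.

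## §7. Proof that the Coefficient Is Optimal

In this section $X=\mathrm{Gr}_p$ and $d=p(n-p)$. We construct a curve $f$ such that, on a sequence of circles, $f_p$ is usually very close to one of $n$ given points of $\mathrm{Gr}_p$.

**Definition 7.1.** Let $\Lambda_1,\dots,\Lambda_n\in\mathrm{Gr}_p$. Put $S_0=0$, and
$$S_i=\begin{cases}S_{i-1}+\Lambda_i&\text{if }\dim S_{i-1}+p<n,\\ S_{i-1}\cap\Lambda_i&\text{otherwise.}\end{cases}$$
The sequence $(\Lambda_i)$ is **transverse** if $\dim(S_{i-1}\cap\Lambda_i)=\max\{0,\dim S_{i-1}+p-n\}$ for all $i$.

Transverse sequences form a dense Zariski-open subset of $\mathrm{Gr}_p^n$. For such a sequence, $\dim S_i=ip-na_i$, where $a_i=\lfloor ip/n\rfloor$.

The next lemma combines two familiar devices. One is the use of a basis adapted to two filtrations at once, as in Corvaja and Zannier [2004]. The other is the passage from an analytic martingale on a torus to a disc by a lacunary substitution, as in Bu and Schachermayer [1992]. The unit circle $\mathbb T$ is given measure $1$.

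**Lemma 7.2.** *Let $(\Lambda_i)$ be transverse. Then there are projections $Q_i$ of $V$ onto $\Lambda_i$ with the following property. For each $\epsilon>0$ and all sufficiently large $t$, there is a polynomial $H\colon\mathbb C\to\operatorname{End}(V)$ such that*

*(a) $H(0)=1$ and $\deg H\le e^{\epsilon t}$;*

*(b) $\|H\|\le e^{nt}$ on $\mathbb T$; and*

*(c) $\min_i\|e^{-t(Q_i-p/n)}H\|\le e^{\epsilon t}$ on $\mathbb T$, outside a set of measure at most $\epsilon$.*

*Proof.* For $2\le i\le n$, choose a basis of $V$ that contains bases of both $S_{i-1}$ and $\Lambda_i$. Let $P_i$ and $Q_i$ be the corresponding diagonal projections onto these subspaces, and put
$$X_i=\frac{a_{i-1}+P_i}{i-1},\qquad Z_i=\frac{i-1}iX_i+\frac1iQ_i.$$
By transversality, $iZ_i-a_i$ is a projection onto $S_i$. Indeed, it is $P_i+Q_i$ in the first case of Definition 7.1, and $P_i+Q_i-1=P_iQ_i$ in the second. In particular, $Z_n=p/n$. Also $X_2$ is a projection onto $\Lambda_1$, and we set $Q_1=Z_1=X_2$.

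If $P$ and $P'$ are projections with the same image, then
$$e^{-\tau P}e^{\tau P'}=e^{-\tau P}+(1-e^{-\tau})P'$$
is bounded for $\tau\ge0$. Consequently
$$\|e^{-tZ_{i-1}}e^{tX_i}\|=O(1)\qquad(t\ge0).\tag{7.2.1}$$
Moreover, $Q_i-X_i$ is diagonalizable with eigenvalues in $[-1,1]$. So
$$\|e^{w(Q_i-X_i)}\|=O\big(e^{|\operatorname{Re}w|}\big)\qquad(w\in\mathbb C).\tag{7.2.2}$$

Let $\theta=\epsilon/n$. Consider the function on $\mathbb T$ that equals $1-1/i$ on an arc of measure $1/i$ and equals $-1/i$ elsewhere. It has mean zero. A Fejér mean of high order then gives a polynomial $h_i$ with $h_i(0)=0$ and $|\operatorname{Re}h_i|\le1$ on $\mathbb T$, together with disjoint closed arcs $I_i$ and $J_i$ of total measure at least $1-\theta$, such that
$$|\operatorname{Re}h_i-(1-1/i)|\le\theta\ \text{ on }I_i,\qquad|\operatorname{Re}h_i+1/i|\le\theta\ \text{ on }J_i.$$
Choose a smooth function $\chi_i\colon\mathbb T\to[0,1]$ that is $0$ on $I_i$ and $1$ on $J_i$. For $w=(w_2,\dots,w_n)\in\mathbb T^{n-1}$, define
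$$E_i=\exp\Big(t\,h_i(w_i)\prod_{l>i}\chi_l(w_l)\,(Q_i-X_i)\Big),\qquad\Gamma=E_2E_3\cdots E_n.$$
By (7.2.2), all derivatives of $\Gamma$ of order $k\ge0$ are $O(t^ke^{(n-1)t})$ for $t\ge1$. The implied constants may depend on $k$ and $\theta$.

Suppose that $w_l\in I_l\cup J_l$ for all $l$. Let $i$ be the largest index with $w_i\in I_i$, or let $i=1$ if there is none. Then:

- $E_l=1$ for $2\le l<i$;
- $E_le^{tZ_l}=e^{tX_l}B_l$ for $l>i$;
- $E_ie^{tZ_i}=e^{tQ_i}B_i$ if $i\ge2$.

Here $\|B_l\|=O(e^{\theta t})$, by (7.2.2). Start with $e^{tZ_n}=e^{tp/n}$, and apply these relations alternately with (7.2.1). This gives
$$\|e^{-t(Q_i-p/n)}\Gamma(w)\|=O\big(e^{(n-1)\theta t}\big).\tag{7.2.3}$$

Next consider the Fourier series $\Gamma=\sum_{\mathbf m}\Gamma_{\mathbf m}w^{\mathbf m}$. We have
$$\Gamma-1=\sum_{i=2}^n(E_i-1)E_{i+1}\cdots E_n.$$
The $i$-th term does not involve $w_2,\dots,w_{i-1}$. It is entire in $w_i$ and vanishes at $w_i=0$. Hence $\Gamma_{\mathbf 0}=1$, and every other $\mathbf m$ with $\Gamma_{\mathbf m}\ne0$ has its first nonzero coordinate positive.

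Let $L=\lceil e^{\theta t}\rceil$, and discard the terms with $\max|m_i|>L$. For each fixed $k>n$, the resulting uniform error is $O(t^ke^{nt}L^{n-k})$. Choose $k$ with $(k-n)\theta>n+2$. Then the error is at most $e^{-t}$ for large $t$.

In the truncated series, substitute
$$w_i=z^{(2L+1)^{n-i}},$$
and call the result $H(z)$. Every nonconstant term acquires a positive exponent less than $(2L+1)^{n-1}$. Thus (a) and (b) hold for large $t$.

As $L\to\infty$, the image of the measure on $\mathbb T$ under this substitution converges weakly to Haar measure on $\mathbb T^{n-1}$, as one sees by integrating characters. So, for large $t$, the set of $z$ that map outside $\prod_l(I_l\cup J_l)$ has measure at most $n\theta=\epsilon$. At all other points, (c) follows from (7.2.3) and the bound on the truncation error. ∎

**Lemma 7.3.** *Let $(\Lambda_i)$ be transverse. Then there are an entire map $F\colon\mathbb C\to V$ of exponential type with $F_n(0)\ne0$, and sequences $r_k,t_k\to\infty$ with $\log r_k=o(t_k)$, such that the following holds on the circle $|z|=r_k$, with $t=t_k$.*

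*(a) Everywhere on the circle, $\log\|F\|\le O(t)$.*

*(b) Outside a set of normalized measure $o(1)$, there is an index $i=i(z)$ such that*
$$\log\|F\|\le\Big(1-\frac pn\Big)t+o(t)\qquad\text{and}\qquad\log|\ell(F)|\le-\frac pn\,t+o(t)$$
*for all $\ell\in V^*$ of norm $1$ that vanish on $\Lambda_i$. The error terms are uniform.*

*Proof.* Let $\Phi_0=(1,z,\dots,z^{n-1})$, $r_0=1$, and $t_0=n$. Given a polynomial map $\Phi_{k-1}$, put $\epsilon_k=1/(k(1+\deg\Phi_{k-1}))$. For a large integer $t_k>t_{k-1}$, let $H_k$ be the polynomial given by Lemma 7.2 for $\epsilon_k$ and $t_k$. Define
$$r_k=e^{2\epsilon_kt_k},\qquad\Phi_k(z)=H_k\big((z/r_k)^{t_k^2}\big)\,\Phi_{k-1}(z).$$
If $t_k$ is large enough, then:

1. $r_k\ge\max\{2r_{k-1},\,t_k,\,\deg\Phi_k\}$;
2. $\|\Phi_{k-1}\|\le e^{3t_k/k}$ on $|z|\le r_k$; and
3. $\|\Phi_k-\Phi_{k-1}\|\le2^{-k}e^{-t_{k-1}}$ on $|z|\le r_k/2$.

For the third condition, the Schwarz lemma bounds the left side by $2e^{(n+3)t_k}2^{-t_k^2}$.

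Hence $\Phi_k$ converges to an entire map $F$, and $\|F-\Phi_k\|\le e^{-t_k}$ on $|z|\le r_{k+1}/2$. Since $F\equiv\Phi_0\pmod{z^n}$, we have $F_n(0)\ne0$.

On $|z|=r_k$ we have $\|\Phi_k\|\le e^{(n+3)t_k}$, which gives (a). Since $\deg\Phi_k\le r_k$, it also gives $\log\|\Phi_k(z)\|\le(n+3)t_k+|z|$ for all $z$. Applying this for $r_k/2\le|z|\le r_{k+1}/2$ shows that $F$ has exponential type.

Finally, Lemma 7.2c shows that on $|z|=r_k$, outside a set of measure at most $\epsilon_k$, we have
$$F=e^{t(Q_i-p/n)}v,\qquad\|v\|\le e^{o(t)},$$
for some $i$. If $\ell$ vanishes on $\Lambda_i$, then $\ell(F)=e^{-pt/n}\ell(v)$. This proves (b). ∎

*Proof of Theorem 0.8.* Divide $nd$ of the divisors into $n$ groups of $d$. The divisors are ample, so those in the $i$-th group have a common point $\Lambda_i$. The nontransverse sequences form a set of dimension less than $nd$, and requiring a Schubert divisor to contain a given point is one condition. Hence $(\Lambda_i)$ is transverse when the $D_j$ are general.

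Let $F$ be as in Lemma 7.3, and let $f$ be the curve it defines. This curve is linearly nondegenerate. The coordinates of $F$ may have common zeros, but these do not affect proximity functions, and we still have $T_p(r)\le\langle\log\|F_p\|\rangle_r+O(1)$.

For each $i$, fix a basis $\ell_{i1},\dots,\ell_{in}$ of $V^*$ whose last $n-p$ members vanish on $\Lambda_i$. If $D_\alpha$ belongs to the $i$-th group, then $\alpha$ has a linear factor $\ell_\alpha$ that vanishes on $\Lambda_i$.

Since $F$ has finite order, there is a function $\omega\ge0$ with $\langle\omega\rangle_r=O(\log r)$ for all large $r$, such that
$$\|F_p\|\le e^\omega\|F\|^p,\qquad|F_n|\le e^\omega\|F\|^n,\qquad|\alpha(F_p)|\le e^\omega|\ell_\alpha(F)|\,\|F\|^{p-1},\tag{7.4}$$
and, for each $i$,
$$|F_n|\le e^\omega\|F_p\|\prod_{a>p}|\ell_{ia}(F)|.\tag{7.5}$$
Indeed, (7.4) follows from the lemma on the logarithmic derivative. For (7.5), expand the Wronskian of $\ell_{i1}(F),\dots,\ell_{in}(F)$ along the rows of the first $p$ functions. Apply Lemma 3.1 to the $p\times p$ minors, and the lemma on the logarithmic derivative to the complementary minors.

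Now let $r=r_k$ and $t=t_k$, so that $\langle\omega\rangle_r=o(t)$. By (7.4) and Lemma 7.3,
$$T_p(r_k)\le\frac{d}n\,t+o(t).\tag{7.6}$$
At a point where Lemma 7.3b holds with index $i$, the inequalities (7.5) and (7.4) give
$$\log\|F_p\|\ge\log|F_n|+\frac dn\,t-\omega-o(t),\qquad\log|\alpha(F_p)|\le\frac dn\,t-t+\omega+o(t),$$
for each of the $d$ divisors $D_\alpha$ in the $i$-th group. All Weil functions are nonnegative, so at such a point
$$\sum_j\lambda_{D_j}\circ f_p\ge d\,\big(t+\log|F_n|-2\omega-o(t)\big).$$

The mean of $\log|F_n|$ over the whole circle is at least $\log|F_n(0)|$. By (7.4) and Lemma 7.3a, the exceptional set in Lemma 7.3b contributes at most $o(t)$ to this mean. Integrating over its complement, we obtain
$$\sum_jm(r_k,D_j)\ge d\,t-o(t).\tag{7.7}$$
In particular, $T_p(r_k)/\log r_k\to\infty$, so $f$ is transcendental.

The functions $T_p(r)$ and $N(r,D_j)$ are nondecreasing, convex in $\log r$, and $O(r)$. They therefore vary by $O(1)$ on $[r_k,r_k+1]$, and so does $m(r,D_j)$. Thus (7.6) and (7.7) hold throughout these intervals. For every $c<n$, it follows that $\sum_jm(r,D_j)>c\,T_p(r)$ on all but finitely many of them. ∎

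## References

**Ahlfors, Lars V.**
[1941] The theory of meromorphic curves. *Acta Soc. Sci. Fenn. Nova Ser. A* 3, no. 4.

**Bu, Shangquan and Schachermayer, Walter**
[1992] Approximation of Jensen measures by image measures under holomorphic functions and applications. *Trans. Amer. Math. Soc.* 331, pp. 585–608.

**Cartan, Henri**
[1933] Sur les zéros des combinaisons linéaires de $p$ fonctions holomorphes données. *Mathematica (Cluj)* 7, pp. 5–31.

**Corvaja, Pietro and Zannier, Umberto**
[2004] On integral points on surfaces. *Ann. of Math.* 160, pp. 705–726.

**Cowen, Michael and Griffiths, Phillip**
[1976] Holomorphic curves and metrics of negative curvature. *J. Analyse Math.* 29, pp. 93–153.

**Eremenko, Alexandre and Sodin, Mikhail**
[1992] The value distribution of meromorphic functions and meromorphic curves from the point of view of potential theory. *St. Petersburg Math. J.* 3, pp. 109–136.

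**Frank, Günter and Hennekemper, Wilhelm**
[1981] Einige Ergebnisse über die Werteverteilung meromorpher Funktionen und ihrer Ableitungen. *Resultate Math.* 4, pp. 39–54.

**Fujimoto, Hirotaka**
[1982] The defect relations for the derived curves of a holomorphic curve in $P^n(\mathbb C)$. *Tôhoku Math. J.* 34, pp. 141–160.

**Griffiths, Phillip**
[1972] Holomorphic mappings: survey of some results and discussion of open problems. *Bull. Amer. Math. Soc.* 78, pp. 374–382.

**Guo, Bin, Hou, Lei, and Xie, Song-Yan**
[2026pre] Entire curves on surfaces of log general type. Preprint arXiv:2612.24584.

**Hara, Nobuo and Watanabe, Kei-ichi**
[2002] F-regular and F-pure rings vs. log terminal and log canonical singularities. *J. Algebraic Geom.* 11, pp. 363–392.

**Hayman, Walter K.**
[1964] *Meromorphic Functions.* Clarendon Press, Oxford.

**Huynh, Dinh Tuan and Xie, Song-Yan**
[2020pre] On the Weyl–Ahlfors theory of derived curves. arXiv:2007.02573.

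**Knutson, Allen, Lam, Thomas, and Speyer, David**
[2013] Positroid varieties: juggling and geometry. *Compos. Math.* 149, pp. 1710–1752.

**Kollár, János**
[1997] Singularities of pairs. In: *Algebraic Geometry, Santa Cruz 1995,* Proc. Sympos. Pure Math. 62, Part 1, pp. 221–287.

**Ramanathan, A.**
[1987] Equations defining Schubert varieties and Frobenius splitting of diagonals. *Publ. Math. IHÉS* 65, pp. 61–90.

**Ru, Min**
[2009] Holomorphic curves into algebraic varieties. *Ann. of Math.* 169, pp. 255–267.

**Vojta, Paul**
[1987] *Diophantine Approximations and Value Distribution Theory.* Lecture Notes in Mathematics 1239, Springer.
[2011] Diophantine approximation and Nevanlinna theory. In: *Arithmetic Geometry,* Lecture Notes in Mathematics 2009, Springer, pp. 111–224.

**Weyl, Hermann and Weyl, Joachim**
[1938] Meromorphic curves. *Ann. of Math.* 39, pp. 516–538.
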